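\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Sym}{\mathrm{S}}
\newcommand{\drho}{\mathrm{d}\rho}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}

\begin{document}

\title[Generically free representations beyond simple groups]{Generically free representations\\ beyond simple groups}
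\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20G05 (primary); 14L24, 17B10 (secondary)}

\begin{abstract}
We prove that an irreducible algebraic group $G \subseteq \GL(V)$, in any characteristic, has trivial scheme-theoretic stabilizer at a generic vector once $\dim V > 2\dim G$. The group need not be simple or connected, the constant $2$ is optimal, and there is a version for reducible $V$. The proof rests on Kempf's instability theorem and uses no classification. We then determine, in every characteristic, which irreducible representations of connected reductive groups are generically free, apart from those that castle down to dimension at most $1000$. The obvious condition on dimensions is sufficient outside seven explicit families. For semisimple groups that are not simple, such a classification was known only in characteristic zero.
\end{abstract}

\maketitle
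\setcounter{tocdepth}{1}
\tableofcontents

Let an algebraic group $G$ act faithfully on a finite-dimensional vector space $V$ over an algebraically closed field $k$ of characteristic $p \ge 0$. The action is \emph{generically free} if the stabilizer of a generic vector is the trivial group scheme. Such a representation yields a versal $G$-torsor and bounds the essential dimension of $G$ by $\dim V - \dim G$ \cite{Mer}. Generic freeness forces $\dim V \ge \dim G$, and the problem is to understand how far this condition is from being sufficient.

Over $\mathbb{C}$, sufficient conditions for semisimple groups go back to \cite{AVE} and \cite{AP}, and the irreducible representations were classified by Elashvili \cite{El} and A.~M.~Popov \cite{Po}. The corresponding results in prime characteristic concern simple groups. For these, Garibaldi and Guralnick \cite{GG1} proved that the Lie algebra acts virtually freely once $\dim V$ exceeds a bound of order $\dim G$, provided $p$ is not special. Burness, Gerhardt and Guralnick \cite{BGG} proved a similar bound for the group of points. The irreducible representations were settled by the memoir \cite{GL} together with \cite{GG1,GG2,GG3}. All of these arguments proceed type by type.

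The paper \cite{GG1} ends by asking for analogues of its main results for semisimple groups, and whether $2\dim G$ can serve as the bound. Our first theorem puts no condition on the type of $G$, on its component group, or on $p$.

\begin{mainthm} \label{A}
Let $V$ be a representation of an algebraic group $G$, with composition factors $V_1, \ldots, V_t$ listed with multiplicity. Suppose that $G$ acts faithfully on $\bigoplus_j V_j$ and that
\[
\sum_{j \,:\, \n V_j \ne 0} \dim V_j > 2 \dim \n
\]
for every nonzero $G$-stable ideal $\n$ of $\Lie(G)$. Then $G$ acts generically freely on $V$.

In particular, if $G \subseteq \GL(V)$ is irreducible and $\dim V > 2 \dim G$, then $G$ acts generically freely on $V$.
\end{mainthm}

When $V$ is completely reducible, the sum is $\dim \n V$, and generic freeness implies $\dim \n V \ge \dim \n$. So in that case the condition is necessary up to the factor $2$. This factor cannot be lowered, even for irreducible representations of semisimple groups (Example \ref{sharp}). For other $V$, the bounds in \cite{GG1,BGG} may also count trivial composition factors, which Theorem \ref{A} does not.

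For connected irreducible groups we find the exact threshold. Let $G \subseteq \GL(V)$ be such a group and let $G'$ be its derived group, so $G$ is $G'$ or $\Gm G'$. Then $V = V_1 \ot \cdots \ot V_m$, and $G'$ is the image of a product of simple irreducible groups $G_i \subseteq \SL(V_i)$. Put
\[
d_i := \dim V_i, \qquad c_i := (\dim V)/d_i.
\]
If $G_i = \SL(V_i)$ and $c_i/2 < d_i < c_i$, \emph{castling} replaces $\SL_{d_i}$ by $\SL_{c_i - d_i}$ and dualizes the other factors. It lowers $\dim V$ and changes neither $\dim V - \dim G$ nor generic freeness (Lemma \ref{castle}). We call $(G,V)$ \emph{reduced} if it has no such factor.

\begin{mainthm} \label{B}
Let $G \subseteq \GL(V)$ be connected and irreducible. Suppose $(G,V)$ is reduced and $\dim V > 1000$. Then $G$ acts generically freely on $V$ if and only if $\dim V > \dim G'$ and $(G,V)$ does not appear in Table \ref{exc}.
\end{mainthm}

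\begin{table}[ht]
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|l|l}
&group and module&conditions\\ \hline
1&some $G_i = \Sp(V_i)$&$d_i > c_i$\\
2&some $G_i = \SO(V_i)$&$d_i \ge c_i + 2$\\
3&some $G_i = \SO(V_i)$&$d_i = c_i + 1$ is odd, $-1 \in G$\\ \hline
4&$\SO_n \times \SO_{n'}$ on $k^n \ot k^{n'}$&$|n-n'| \le 1$\\
5&$\SL_n \times \SL_2$ on $\Sym^2 k^n \ot k^2$&$p \ne 2$\\
6&$\SO_n$ on the large composition factor of $\Sym^2 k^n$&$p \ne 2$\\
7&$\SL_n$ on $k^n \ot (k^n)^{[q]}$ or $k^n \ot (k^{n*})^{[q]}$&$q = p^e > 1$
\end{tabular}
\caption{The exceptions in Theorem \ref{B}. In rows 4--7, $G'$ is the image of the group listed, and $[q]$ denotes a Frobenius twist.} \label{exc}
\end{table}

Every pair castles to a reduced one, so the theorem decides, for instance, every case with $\dim V > \dim G + 1000$. It follows from \cite{El,Po} when $p = 0$, and from \cite{GL,GG1,GG2,GG3} when $G$ is simple. The new case is that of non-simple groups in prime characteristic, although the proof covers all cases together and uses none of these classifications. Reduced pairs of dimension at most $1000$ include further exceptions, such as the half-spin representation of dimension $128$. We do not list those, but Proposition \ref{region} settles many small cases.

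\subsection*{Remarks on the proof}
As in \cite{AP,GG1,BGG}, we show that each family of nontrivial elements has dimension smaller than the codimension of the fixed spaces of its members. The papers \cite{GG1,BGG} estimate that codimension by counting the conjugates needed to generate. We instead bound the dimension of the family. In an irreducible group, the elements $x$ with $\rk(x-1) = r$ form a variety of dimension at most $2r \dim G/\dim V$, and the same holds for elements of rank $r$ in the Lie algebra.

Two known ideas go into this bound. A tensor with irreducible symmetry is semistable \cite{Ke}, and so has large weighted slice rank; see \cite[\S3.1]{CLZ}. Also, tangent spaces to a rank locus are spaces of matrices with a large common zero block, as exploited by Cohen and Moshkovitz \cite{CM}. What we add is their application to a linear group and its Lie algebra, where they make orbit maps and their separability irrelevant.

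For Theorem \ref{B} we also use L\"ubeck's tables \cite{Lu} and a convexity estimate modeled on Kac's treatment of the fundamental region for quivers \cite{Kac}.

\subsection*{Notation}
An \emph{algebraic group} is a smooth affine group scheme of finite type over $k$, possibly disconnected. We write $\g = \Lie(G)$. Kernels and stabilizers are group schemes, so $G_v = 1$ means that $G_v(k) = 1$ and $\g_v = 0$. The set of $v$ with $G_v = 1$ is constructible. Generic freeness is unaffected by enlarging $k$, and from \S\ref{test.sec} on we assume that $k$ is uncountable. A property holds for \emph{very general} $v$ if it holds off a countable union of proper closed subsets. For $H \subseteq \GL(A)$ we put $\hat{H} := \Gm H$. A simple irreducible $H \subseteq \SL(A)$ is \emph{classical} if it equals $\SL(A)$, $\Sp(A)$ or $\SO(A)$, and we regard $\Sp_2$ as $\SL_2$.

\section{Key inequalities}

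We use Kempf's theorem \cite[Th.~3.4, Cor.~3.5]{Ke} in the following form. Let a semisimple group $L$ act linearly on a space containing a vector $e \ne 0$, and suppose that $\lim_{t \to 0} \la(t)e = 0$ for some cocharacter $\la$ of $L$. Then there is a proper parabolic subgroup $P_e$ of $L$ that depends only on the line $ke$ and satisfies $P_{ge} = gP_eg^{-1}$ for $g \in L(k)$. In particular, $P_e$ contains every element of $L(k)$ that stabilizes $ke$.

\begin{lem} \label{ss}
Let a group $\Gamma$ act irreducibly on a space $V$ of dimension $N$, and let $U \subseteq \End(V)$ be a subspace stable under conjugation by $\Gamma$. If $K, I \subseteq V$ are subspaces with $\dim V/K = \dim I = r$, then
\[
\dim \{ y \in U \mid yK \subseteq I \} \le \frac{2r}{N} \dim U.
\]
\end{lem}

\begin{proof}
Let $U'$ be the space on the left and put $u := \dim U$, $u' := \dim U'$. Suppose $u'N > 2ru$, so that $0 < r < N$. The group $L := \SL(V) \times \SL(V^*)$ acts on $\End(V) = V \ot V^*$, and
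\[
U' = U \cap (I \ot V^* + V \ot K^\perp).
\]
Choose a cocharacter $\la$ of $L$ with weight $N-r$ on $I$ and on $K^\perp$, and weight $-r$ on complements to these. Its weights on $V \ot V^*$ are at least $-2r$, and those on $I \ot V^* + V \ot K^\perp$ are at least $N-2r$. Extend a basis of $U'$ to a basis of $U$ and let $e \in \wedge^u (V \ot V^*)$ be its wedge product. Every weight occurring in $e$ is at least
\[
u'(N-2r) - 2r(u-u') = u'N - 2ru > 0,
\]
so Kempf's theorem applies to $e$.

Each $\gamma \in \Gamma$ acts on $V$ and on $V^*$. Rescaling these two operators gives an element of $L(k)$ that stabilizes $U$, and so lies in $P_e$. But $P_e$ preserves a proper nonzero subspace of $V$ or of $V^*$. This contradicts irreducibility.
\end{proof}

\begin{prop} \label{tangent}
Let $\rho \colon G \to \GL(V)$ be an irreducible representation of an algebraic group and let $\nu \in k$. Let $X$ be a locally closed subvariety of $G$ (resp.\ $\g$) on which $\rho(x) - \nu$ (resp.\ $\drho(x) - \nu$) has constant rank $r$. Let $T \subseteq \g$ be the tangent space to $X$ at any point, left-translated to the identity in the case of $G$. Then for every $G$-stable subspace $\n \subseteq \g$,
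\[
\dim \drho(T \cap \n) \le \frac{2r}{\dim V} \dim \drho(\n).
\]
\end{prop}

\begin{proof}
The tangent space at $z$ to the variety of operators of rank exactly $r$ consists of the operators that map $\ker z$ into $\operatorname{im} z$. As $X$ is reduced, the map $x \mapsto \rho(x) - \nu$ (resp.\ $\drho(x) - \nu$) is a morphism from $X$ to this variety. Let $K$ and $I$ be the kernel and image of its value at the chosen point $x$, and let $y \in T$.

For $X \subseteq \g$ we get $\drho(y)K \subseteq I$. For $X \subseteq G$ we get $\rho(x)\,\drho(y)K \subseteq I$, which is the same statement because $\rho(x)I = I$. Now apply Lemma \ref{ss} with $\Gamma = G(k)$ and $U = \drho(\n)$.
\end{proof}

Taking $\n = \g$ gives the following.

\begin{cor} \label{locus}
Let $G \subseteq \GL(V)$ be irreducible and let $\nu \in k$. The elements $x$ of $G$, or of $\g$, with $\rk(x-\nu) = r$ form a variety of dimension at most $2r \dim G/\dim V$. $\hfill\qed$
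\end{cor}

\section{Proof of Theorem \ref{A}}

\begin{proof}[Proof of Theorem \ref{A}]
Put $N_j := \dim V_j$. Let $r_j(x)$ be the rank on $V_j$ of $x-1$ if $x \in G(k)$, and of $x$ if $x \in \g$. Partition $G \setminus \{1\}$ and $\g \setminus \{0\}$ into finitely many locally closed subvarieties $X$ on which all the $r_j$ are constant. By faithfulness, the $r_j$ are not all zero on $X$.

The vectors fixed (in the case of $\g$, killed) by a given $x \in X$ form a subspace of codimension at least $\sum r_j$. The union of these subspaces therefore has dimension at most $\dim X + \dim V - \sum r_j$. So it suffices to prove that $\dim X < \sum r_j$.

Renumber the $V_j$ so that the ratios $s_j := r_j/N_j$ are nondecreasing, and put $s_0 := 0$. Let $\n_j$ be the ideal of elements of $\g$ that kill $V_1, \ldots, V_j$. It is $G$-stable, with $\n_0 = \g$ and $\n_t = 0$. We have
\begin{equation} \label{hall}
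2 \dim \n_{j-1} < N_j + \cdots + N_t \qquad (1 \le j \le t),
\end{equation}
by hypothesis if $\n_{j-1} \ne 0$ and trivially otherwise.

Let $T \subseteq \g$ be the tangent space at a point on a component of $X$ of maximal dimension, translated as in Proposition \ref{tangent}. The images of $T \cap \n_{j-1}$ and $\n_{j-1}$ in $\End(V_j)$ are $(T \cap \n_{j-1})/(T \cap \n_j)$ and $\n_{j-1}/\n_j$. Applying that proposition to each $V_j$ and summing by parts gives
\begin{align*}
\dim X \le \dim T &\le \sum_j 2s_j (\dim \n_{j-1} - \dim \n_j) = \sum_j (s_j - s_{j-1}) \cdot 2\dim \n_{j-1} \\
&< \sum_j (s_j - s_{j-1})(N_j + \cdots + N_t) = \sum_j r_j.
\end{align*}
The last inequality is \eqref{hall}, and it is strict because $s_t > 0$.
\end{proof}

\begin{eg}[sharpness] \label{sharp}
Suppose $p \ne 2$ and let $\Gamma \subset \GL_d$ be a finite irreducible group. The image $G$ of $\Gamma \times \OO_{d+1}$ is irreducible on $V = k^d \ot k^{d+1}$, and $\dim V = 2\dim G$. A generic vector is a list of $d$ vectors in $k^{d+1}$, and it is fixed by a reflection. So the inequality in Theorem \ref{A} has to be strict.

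For connected examples in any characteristic, put $d = 2^j$ and let $G$ be the image of $\SL_2^{\,j} \times \Sp_{d+2}$ on $V = (k^2)^{\ot j} \ot k^{d+2}$. Every vector is fixed by a symplectic transvection, and $\dim V/\dim G \to 2$ as $j \to \infty$.
\end{eg}

\section{Lemmas on eigenspaces}

Let $x$ be an operator on a space $A$ of dimension $n$. Write $a_{\la,j}$ for the number of its Jordan blocks with eigenvalue $\la$ and size at least $j$, so $\sum a_{\la,j} = n$. Put
\[
r(x) := n - \max_\la a_{\la,1}, \qquad D(x) := n^2 - \sum a_{\la,j}^2, \qquad \delta(x) := D(x)/n^2.
\]
Thus $r = r(x)$ is the codimension of a largest eigenspace, and $D = D(x)$ is the dimension of the $\GL(A)$-conjugacy class of $x$. Directly from the definitions,
\begin{equation} \label{rD}
nr \le D \le 2nr - r^2, \qquad \text{and $D \ge 2n-2$ if $x$ is not scalar.}
\end{equation}
When $x$ acts on another space $M$, we write $r_M(x)$ for the codimension of a largest eigenspace there.

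The next two lemmas hold both for elements of general linear groups and for elements of their Lie algebras, with the corresponding actions on tensors. Given an eigenvalue $\nu$ on a tensor product, we put $\la' := \nu/\la$ in the group case and $\la' := \nu - \la$ in the Lie algebra case.

\begin{lem} \label{tensor}
Let $x = (x_1, \ldots, x_m)$ act on $V = A_1 \ot \cdots \ot A_m$, and put $\delta_i := \delta(x_i)$. Then for all $i$, and all $j \ne i$,
\[
\frac{r_V(x)}{\dim V} \ge \frac{r(x_i)}{\dim A_i} \quad \text{and} \quad \frac{r_V(x)}{\dim V} \ge \frac{\delta_i + \delta_j}{2} + \frac{(\delta_i - \delta_j)^2}{8}.
\]
\end{lem}

\begin{proof}
Triangularize the other components of $x$. This filters $V$ with quotients $A_i$, or $A_i \ot A_j$, on which the operator is altered only by a scalar. Ranks are superadditive in a filtration. This proves the first inequality and reduces the second to $m = 2$.

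Let $a_{\la,l}$ and $b_{\la,l}$ be the numbers attached to $x_1$ and $x_2$. The $\nu$-eigenspace in $A_1 \ot A_2$ is a space of homomorphisms of $k[t]$-modules $A_1^* \to A_2$, and its dimension is
\begin{equation} \label{hom}
\sum_{\la,l} a_{\la,l}\, b_{\la',l}.
\end{equation}
By Cauchy--Schwarz this is at most $\sqrt{\alpha\beta}\, \dim V$, where $\alpha = 1-\delta_1$ and $\beta = 1-\delta_2$. Finally,
\[
\frac{\alpha+\beta}{2} - \sqrt{\alpha\beta} = \frac{(\alpha-\beta)^2}{2(\sqrt{\alpha}+\sqrt{\beta})^2} \ge \frac{(\alpha-\beta)^2}{8}. \qedhere
\]
\end{proof}

\begin{lem} \label{quad}
In every characteristic, $r_{\Sym^2 A}(x) \ge D/2$ and $r_{\wedge^2 A}(x) \ge D/2 - r$.
\end{lem}

\begin{proof}
Let $Q$ be $\Sym^2$ or $\wedge^2$. Fix an eigenvalue $\nu$ on $Q(A)$, and write $\rk M$ for the rank of $x - \nu$ on $M$. By \eqref{hom},
\begin{equation} \label{square}
\rk (A \ot A) = D + \tfrac12 \sum_{\la,j} (a_{\la,j} - a_{\la',j})^2.
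\end{equation}
Decompose $A$ into Jordan blocks $B$. Then $Q(A)$ is the direct sum of the $Q(B)$ and of one copy of $B \ot B'$ for each unordered pair of distinct blocks. Hence
\[
\rk Q(A) = \tfrac12 \rk(A \ot A) - \sum_B \varepsilon(B), \quad \text{where } \varepsilon(B) := \tfrac12 \rk(B \ot B) - \rk Q(B).
\]

Let $B$ have size $b$ and eigenvalue $\la$. If $\la' \ne \la$, then $x - \nu$ is invertible on $B \ot B$, so $\varepsilon(B) = -b/2$ for $\Sym^2$ and $\varepsilon(B) = b/2$ for $\wedge^2$. If $\la' = \la$, then $\rk(B \ot B) = b^2 - b$. In this case the cokernel of $x-\nu$ on $B \ot B$ is spanned by $e \ot B$ for a cyclic vector $e$, since modulo the image one can move $x$ from the first factor to the second. So the cokernel has dimension at most $b$ on $\Sym^2 B$ and at most $b-1$ on $\wedge^2 B$. That is, $\varepsilon(B) \le 0$ for $\Sym^2$ and $\varepsilon(B) \le b-1$ for $\wedge^2$. This proves the claim for $\Sym^2$.

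For $\wedge^2$, choose $\mu$ with $a := a_{\mu,1} = n-r$. If $\mu' = \mu$, then $\sum \varepsilon(B) \le n - a = r$ and we are done. Otherwise put $a' := a_{\mu',1}$. Then
\[
\sum \varepsilon(B) \le n - \tfrac12(a+a') = r + \tfrac12(a-a'),
\]
while \eqref{square} gives $\rk(A \ot A) \ge D + (a-a')^2$. The claim follows because $a-a'$ is an integer.
\end{proof}

We need two facts from \cite[Th.~4.4, Th.~5.1 and the accompanying tables]{Lu}. The first also uses Steinberg's tensor product theorem \cite{St}.
\begin{itemize}
\item[(L1)] If $H \subseteq \SL(A)$ is simple, irreducible and not classical, then $\dim H < 3\dim A$. (The ratio is largest for $E_6$ in dimension $27$.)
\item[(L2)] Take a simple group of classical type and rank $\ell > 11$, with natural module $A$, and not of type $B$ if $p = 2$. Consider its nontrivial restricted irreducible modules of dimension at most $\ell^3/8$ in type $A$, or at most $\ell^3$ in the other types. Up to duality, each is $A$ or the large composition factor of $\wedge^2 A$, of $\Sym^2 A$ (for $p \ne 2$), or of $A \ot A^*$ (in type $A$). The remaining composition factors have total dimension at most $2$.
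\end{itemize}

For a simple irreducible $H \subseteq \SL(A)$ with $\dim A = n$, define
\[
W(H) := \begin{cases}
n^2 & \text{if $H = \SL(A)$,}\\
n^2/2 & \text{if $H = \SO(A)$,}\\
n^2/2 + n & \text{if $H = \Sp(A)$ and $n \ge 4$,}\\
\min(n^2, 6n) & \text{otherwise.}
\end{cases}
\]
In all cases $W(H) \le n^2$.

\begin{lem} \label{class}
Let $x$ belong to $\hat{H}(k)$ or to $\Lie(\hat{H})$, and let $h$ be the dimension of the variety of $\GL(A)$-conjugates of $x$ lying in $\hat{H}$, respectively in $\Lie(\hat{H})$. Then $h \le W(H)\,\delta(x)$. If $H$ is $\SO(A)$ or $\Sp(A)$, then $h \le D/2 + r$.
\end{lem}

\begin{proof}
Always $h \le D = n^2\delta(x)$, and $r \le n\delta(x)$ by \eqref{rD}. If $H$ is not classical, then Corollary \ref{locus} applied to $\hat{H}$ gives $h \le 2r(\dim H+1)/n$, which is at most $6r$ by (L1).

Now let $H$ be $\SO(A)$ or $\Sp(A)$. Let $F$ be $\Sym^2 A^*$ or $\wedge^2 A^*$ respectively, and let $f \in F$ be the form defining $H$. Its $\GL(A)$-orbit $F^\circ$ is open in $F$, and $f$ is an eigenvector of every element of $\hat{H}(k)$ and of $\Lie(\hat{H})$.

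Consider the variety of pairs $(y,f')$ such that $y$ is conjugate to $x$ and $f' \in F^\circ$ is an eigenvector of $y$. Projecting to $y$ shows that its dimension is at most $D + \dim F - r_F(x)$. Projecting equivariantly to $F^\circ$ shows that its dimension is at least $\dim F + h$. Thus $h \le D - r_F(x)$. By Lemma \ref{quad}, $h \le D/2$ for $\SO(A)$ and $h \le D/2 + r$ for $\Sp(A)$.
\end{proof}

\section{Test elements} \label{test.sec}

Let $L = L_1 \times \cdots \times L_m$, where each $L_i \subseteq \GL(A_i)$ is an algebraic group containing the scalars. Let $L$ act on $V$ so that these scalars act by scalars. Then $\bar{L} := \prod L_i/\Gm$ acts on $\mathbb{P}(V)$.

A \emph{test element} is a tuple $x = (x_i)$ in $L(k)$ or $\Lie(L)$ such that some $x_i$ is not scalar and all eigenvalues of all $x_i$ are algebraic over the prime field. We put $h(x) := \sum h_i$, where $h_i$ is the dimension of the variety of $\GL(A_i)$-conjugates of $x_i$ in $L_i$, respectively in $\Lie(L_i)$.

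\begin{lem} \label{test}
\begin{enumerate}
\item Every nontrivial closed subgroup scheme of $\bar{L}$ contains the image of a test element, either as a $k$-point or in its Lie algebra.
\item A very general $v \in V$ is not an eigenvector of any test element $x$ such that $h(x) < r_V(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If the subgroup has a nontrivial $k$-point, then it has one that is unipotent or of finite order. Otherwise $p > 0$ and its Lie algebra is nonzero. The $p$-mapping is semilinear on the abelian $p$-subalgebra generated by one element, so there is some $y \ne 0$ with $y^{[p]} \in \{0,y\}$. In either case, lift the element to $L$ or $\Lie(L)$. After adjusting each component by a scalar, its eigenvalues are roots of unity, or lie in $\mathbb{F}_p$.

(2) Test elements fall into countably many tuples of $\GL(A_i)$-classes. Fix one tuple and a value $r > h(x)$ of $r_V(x)$. The eigenvectors of the corresponding test elements sweep out a set of dimension at most $h(x) + \dim V - r < \dim V$.
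\end{proof}

Suppose that a very general $v$ is an eigenvector of no test element. Then $\bar{L}$ acts generically freely on $\mathbb{P}(V)$, and in particular it embeds in $\PGL(V)$. Any algebraic group $G \subseteq \GL(V)$ whose image in $\PGL(V)$ lies in $\bar{L}$ is then generically free on $V$, because $G_v$ embeds in the stabilizer of $[v]$.

For the rest of the paper, $G$, $G_i$, $V_i$, $d_i$ and $c_i$ are as in the paragraph before Theorem \ref{B}, numbered so that $d_1 \ge d_2 \ge \cdots \ge d_m \ge 2$. We put
\[
N := \dim V, \qquad w_i := W(G_i)/N, \qquad S := \sum w_i.
\]
Take $L = \prod \hat{G}_i$, so that $\bar{L}$ is a closed subgroup of $\PGL(V)$ containing the image of $G$. Suppose $m \ge 2$ and let $x$ be a test element. Let $\delta_i \ge \delta_j$, with $i \ne j$, be the two largest of the numbers $\delta_l = \delta(x_l)$, and put $\eta := \delta_i - \delta_j$. Lemma \ref{class} gives $h(x)/N \le \sum w_l\delta_l \le S\delta_j + w_i\eta$. Comparing with Lemma \ref{tensor}, we obtain
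\begin{equation} \label{gap}
\frac{r_V(x) - h(x)}{N} \ge (1-S)\,\delta_j + \Bigl(\frac12 - w_i\Bigr)\eta + \frac{\eta^2}{8}.
\end{equation}
As $\delta_j$ and $\eta$ are not both zero, this proves the following in every dimension.

\begin{prop} \label{region}
If $m \ge 2$, $S < 1$ and $w_i \le 1/2$ for all $i$, then $G$ acts generically freely on $V$. $\hfill\qed$
\end{prop}

\begin{eg}[generic tensors]
Suppose that $G_i = \SL(V_i)$ for all $i$, that $(G,V)$ is reduced, and that $N > \dim G'$. We claim that $G$ is generically free unless $(d_i)$ is $(3,3,3)$ or $(2,2,2,2)$. For $p = 0$ this is known; see \cite[\S5]{CR}, where it is applied to essential dimension.

The hypotheses give $d_i \le c_i/2$ for all $i$, so $w_i \le 1/2$ and $m \ge 3$. If $m = 3$, they also give $d_3 \ge 3$. The quantity $N - \sum d_i^2$ increases with $d_1$ in the range $d_2 \le d_1 \le c_1/2$, so it is at least
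\[
d_2^2(d_3 \cdots d_m - 2) - \sum_{i \ge 3} d_i^2.
\]
This is at least $d_3^2(d_3-3)$ if $m = 3$, and at least $d_2^2(2^{m-2}-m)$ if $m \ge 4$. Equality throughout, with value zero, occurs only in the two excluded formats. In all other cases $S < 1$ and the proposition applies.
\end{eg}

\section{Castling and the exceptions}

Castling is classical \cite{El,SK}. We check that it respects scheme-theoretic stabilizers.

\begin{lem} \label{castle}
Castling preserves $\dim V - \dim G$ and generic freeness.
\end{lem}

\begin{proof}
Write $V = A \ot k^d$ with $d < c = \dim A$. Then $G$ is the image of $H \times \SL_d$, where $H \subseteq \GL(A)$ is generated by the other simple factors, together with $\Gm$ if $\Gm \subseteq G$. We have $\dim V - \dim G = d(c-d) + 1 - \dim H$, which is unchanged by $d \mapsto c-d$.

A generic $v$ is an injection $(k^d)^* \to A$. Let $E$ be its image and let $\omega \in \wedge^d A$ be the image of the standard generator of $\wedge^d (k^d)^*$. If $H \supseteq \Gm$, then $G_v$ is the stabilizer of $E$ in $H/\Gm$, which is also the stabilizer of $E^\perp \subseteq A^*$. Otherwise $H \subseteq \SL(A)$ and $G_v \cong H_\omega/(H \cap \mu_d)$. The isomorphism $\wedge^d A \cong \wedge^{c-d} A^*$ of $\SL(A)$-modules preserves decomposable vectors. Moreover $H \cap \mu_d = H \cap \mu_{c-d}$, because the scalars in $H$ lie in $\mu_c$. So the generic stabilizers on the two sides are isomorphic.
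\end{proof}

View $v \in V$ as a linear map from the dual of $\bigotimes_{j \ne i} V_j$ to $V_i$, and write $E_i(v)$ for its image. For generic $v$, this is a generic subspace of dimension $\min(c_i,d_i)$. For $y \in \GL(V_i)$, the operator $y \ot 1$ fixes $v$ if and only if $y$ fixes $E_i(v)$ pointwise, and similarly for the Lie algebra.

\begin{prop} \label{nec}
Suppose $N > 1000$. If $N \le \dim G'$, or if $(G,V)$ appears in Table \ref{exc}, then $G$ does not act generically freely.
\end{prop}

\begin{proof}
The case $N < \dim G'$ is clear. Suppose $N = \dim G'$ and $G'$ is generically free. Then $G'$ has an open orbit isomorphic to $G'$. This orbit is affine and misses $0$, so its complement is a hypersurface. Since $G'$ has no nontrivial characters, an equation of the hypersurface is a nonconstant invariant. That is incompatible with a dense orbit.

Now let $v$ be generic. In rows 1--3, put $E := E_i(v)$ and write $\langle\ ,\ \rangle$ for the bilinear form on $V_i$. In row 1, a transvection along a nonzero vector of $E^\perp$ fixes $E$ pointwise. In row 2, choose independent $u, u' \in E^\perp$. Then $a \mapsto \langle u,a \rangle u' - \langle u',a \rangle u$ is a nonzero element of $\Lie(G_i)$ that kills $E$. In row 3 we have $p \ne 2$, and the reflection $s$ fixing $E$ satisfies $-s \in G_i$. Since $-1 \in G$, it follows that $s \ot 1 \in G_v$.

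In row 4, say $n \ge n'$. Pulling back along $v$ puts a second, generic, quadratic form on $(k^{n'})^*$. If $p \ne 2$, diagonalize the two forms simultaneously. Changing the signs of two coordinates, and acting trivially on the orthogonal complement of the image of $v$, gives a nontrivial element of $G_v$. If $p = 2$, then $n = n'$ is even and $v$ identifies the two spaces. Write the two polar forms as $b_1$ and $b_2 = b_1(t\,\cdot\,,\cdot)$. The operator $t$ is not scalar, and
\[
b_1(ta,a) = b_2(a,a) = 0, \qquad b_2(ta,a) = b_1(ta,ta) = 0
\]
for all $a$. So $t$ lies in both orthogonal Lie algebras, and $\g_v \ne 0$.

In rows 5 and 6, $v$ is a generic pair of symmetric tensors, or is represented by a generic self-adjoint operator of trace zero. It is diagonal in a suitable basis, orthonormal in row 6, and is again fixed by sign changes. In row 7, $v$ is an invertible matrix. Its stabilizer in $\SL_n(k)$ is the fixed group of a Steinberg endomorphism, so it is isomorphic to $\SL_n(q)$ or $\mathrm{SU}_n(q)$ and is not central.
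\end{proof}

In the next two sections we assume:
\begin{equation} \label{standing}
\text{$(G,V)$ is reduced and not in Table \ref{exc}, \quad $N > 1000$, \quad $N > \dim G'$.}
\end{equation}
If $G_i = \SL(V_i)$, then $d_i \ge c_i$ would force $\dim G' > N$. Hence
\begin{equation} \label{sizes}
d_i \le c_i/2, \quad d_i \le c_i, \quad d_i \le c_i + 1 \qquad \text{for $G_i = \SL$, $\Sp$, $\SO$ respectively.}
\end{equation}
As $N > 1000$, it follows that $c_i \ge 32$ whenever $G_i$ is classical. Also $c_i \ge 32$ for all $i \ge 2$, because then $d_i \le \sqrt{N}$.

\section{The case $c_1 \ge 12$}

Assume \eqref{standing} and $c_1 \ge 12$, so $m \ge 2$. If $G_i$ is not classical, then $w_i \le 6/c_i \le 1/2$. If $G_i = \SL(V_i)$, then $w_i \le 1/2$ by \eqref{sizes}. If $G_i$ is orthogonal or symplectic, then \eqref{sizes} gives
\begin{equation} \label{half}
w_i \le \tfrac12 + 1/c_i \le \tfrac12 + \tfrac1{32} < 0.532.
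\end{equation}

\begin{lem} \label{sum}
$S < 15/16$.
\end{lem}

\begin{proof}
Put $e := N/(d_1d_2)$ and $\tau := \sum_{i \ge 3} w_i$. If $l := m-2$ is positive, then $2^{l-1}d_3^3 \le N$, so
\[
\tau \le l\,d_3^2/N \le l\, 2^{-2(l-1)/3} N^{-1/3} < 0.126.
\]
Consequently, if $w_1$ or $w_2$ is at most $1/4$, then $S < 0.25 + 0.532 + 0.126 < 15/16$. This covers the following cases: $G_1$ is not classical and $c_1 \ge 24$; $G_2$ is not classical; $e \ge 4$ (where $w_2 \le d_2^2/N \le 1/e$).

If $G_1$ is not classical and $12 \le c_1 \le 23$, then $\sum_{i \ge 2} d_i^2 \le c_1^2$, so $S \le 6/c_1 + c_1^2/1000 < 0.8$.

We are left with $G_1$ and $G_2$ classical and $e \le 3$. Suppose $e = 1$, so $c_1 = d_2$ and $c_2 = d_1$. By \eqref{sizes}, neither factor is special linear and $d_1 - d_2 \le 1$. Two orthogonal factors give row 4 of Table \ref{exc}. For $\SO_a \times \Sp_b$ we have $\dim G' - N = (a-b)(a-b-1)/2 \ge 0$, and for two symplectic factors $\dim G' > N$. So $e = 1$ does not occur.

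Thus $e$ is $2$ or $3$, whence $m = 3$ and $\tau < 0.009$. For $i = 1, 2$, put $\kappa_i := 1$ if $G_i$ is special linear and $\kappa_i := 1/2$ otherwise. Then $w_i \le \kappa_i d_i^2/N + 1/32$. If $e = 2$ and $\kappa_1 = \kappa_2 = 1$, then \eqref{sizes} forces $d_1 = d_2$ and $\dim G' = N+1$, which is excluded. Therefore
\[
\frac{\kappa_1 d_1^2}{N} \cdot \frac{\kappa_2 d_2^2}{N} = \frac{\kappa_1\kappa_2}{e^2} \le \frac18.
\]
So one of $w_1, w_2$ is at most $1/\sqrt{8} + 1/32 < 0.386$, and $S < 0.386 + 0.532 + 0.009 < 15/16$.
\end{proof}

\begin{prop} \label{large}
If \eqref{standing} holds and $c_1 \ge 12$, then $G$ acts generically freely.
\end{prop}

\begin{proof}
Let $v$ be very general and suppose $G_v \ne 1$. By Lemma \ref{test}, some $g \in G_v(k)$ or $g \in \g_v$ agrees up to a scalar with the action of a test element $x$ such that $h(x) \ge r_V(x)$. The right side of \eqref{gap} is then not positive, so $w_i > 1/2$. Hence $G_i$ is orthogonal or symplectic, and \eqref{half} gives
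\[
\Bigl(\frac12 - w_i\Bigr)\eta + \frac{\eta^2}{8} \ge -\frac{\eta}{c_i} + \frac{\eta^2}{8} \ge -\frac{2}{c_i^2}.
\]
If $\delta_j > 0$, then $\delta_j \ge 1/d_j \ge 1/c_i$ by \eqref{rD}. Lemma \ref{sum} and $c_i \ge 32$ then give $(1-S)\delta_j > 1/(16c_i) \ge 2/c_i^2$, a contradiction. So $\delta_j = 0$, which means that $x_i$ is the only non-scalar component of $x$.

Thus $g = y \ot 1$ for a non-scalar $y$ in $\hat{G}_i(k)$ or $\Lie(\hat{G}_i)$, and $y$ fixes, respectively kills, every vector of $E := E_i(v)$. In particular $E \ne V_i$. By \eqref{sizes}, $G_i = \SO(V_i)$ and $d_i = c_i + 1$, so $E = u^\perp$ for a nonsingular vector $u$. The quadratic form is nonzero on $E$, so the multiplier of $y$ is trivial. That is, $y$ lies in $\OO(V_i)$ or in its Lie algebra.

In the Lie algebra case, $ya = \langle u,a \rangle u'$ for some $u'$. The identity $\langle ya,a \rangle = 0$ for all $a$ then forces $u' = 0$, a contradiction. In the group case, $y$ is the reflection in $u$. A reflection lies in $\Gm \SO(V_i)$ only if $d_i$ is odd, and then $-y \in G_i$. So $-1 = (y \ot 1)(-y \ot 1)$ lies in $G$. This is row 3 of Table \ref{exc}, contrary to \eqref{standing}.
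\end{proof}

\section{The case $c_1 \le 11$}

\begin{prop} \label{small}
If \eqref{standing} holds and $c_1 \le 11$, then $G$ acts generically freely.
\end{prop}

\begin{proof}
Put $c := c_1$ and write $V = V_1 \ot C$, where $\dim C = c$. We allow $c = 1$. Since $c < 32$, the group $G_1$ is not classical. As $\dim \hat{G} \le \dim G_1 + c^2$, Theorem \ref{A} applied to $\hat{G}$ lets us assume that
\begin{equation} \label{left}
N \le 2\dim G_1 + 2c^2.
\end{equation}
By (L1), $\dim G_1 < 3N/c$, so $(c-6)N < 2c^3$. For $7 \le c \le 11$ this contradicts $N > 1000$. Hence $c \le 6$, and \eqref{left} gives $\dim G_1 \ge 465$ and $d_1 \le 2\dim G_1 + 2$.

\subsubsection*{The possible modules}
The group $G_1$ is thus of type $A$, $B$, $C$ or $D$. When $p = 2$, we replace type $B$ by type $C$ using the bijective isogeny between them, which does not change the image in $\GL(V_1)$. Let $K$ be the classical group of the same type, with natural module $A$ of dimension $n$. Then $n \ge 22$ if $K = \SL(A)$, and $n \ge 30$ otherwise.

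In these ranks, $2\dim G_1 + 2$ is below the bound in (L2), and it is at most $2n^2$. Apply (L2) and Steinberg's tensor product theorem. Twisting by Frobenius or by a graph automorphism does not change the image, so we may assume that $G_1$ is the image of $K$ on one of the following modules $V_1$:
\begin{enumerate}
\item[(i)] $\wedge^2 A$, or $\Sym^2 A$ with $p \ne 2$, for $K = \SL(A)$;
\item[(ii)] the large composition factor of $A \ot A^*$, for $K = \SL(A)$;
\item[(iii)] the large composition factor of $\wedge^2 A$, or of $\Sym^2 A$ with $p \ne 2$, for $K = \SO(A)$ or $\Sp(A)$;
\item[(iv)] $A \ot A'$, where $A'$ is a nontrivial Frobenius twist of $A$ or $A^*$.
\end{enumerate}
The condition $N > \dim G'$ and rows 5 and 6 of Table \ref{exc} give $c \ge 3$ in (i), and $c \ge 2$ in (ii) and (iii). In (iv), inequality \eqref{left} and row 7 leave only $K = \SL(A)$ with $c = 2$, and $K = \Sp(A)$ with $c = 1$.

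We apply \S\ref{test.sec} to $L = \hat{K} \times \GL(C)$. It suffices to show that a very general $v$ is not an eigenvector of any test element $(x,z)$. Write $r = r(x)$, $D = D(x)$, $h = h(x,z)$ and $r_V = r_V(x,z)$. The contribution of $z$ to $h$ is at most $c^2 - c \le 5c$. If $x$ is scalar, then $z$ is not, and $r_V \ge d_1 > 30 \ge h$. So assume $x$ is not scalar.

\subsubsection*{Cases (i)--(iii)}
Lemma \ref{tensor} gives $r_V \ge c\, r_{V_1}(x)$. Passing to the large composition factor lowers a rank by at most $2$. We estimate $r_{V_1}(x)$ by Lemmas \ref{tensor} and \ref{quad}, and $h$ by Lemma \ref{class}. By \eqref{rD}, we have $r \le D/22$ and $D \ge 42$ in (i) and (ii), and $r \le D/30$ and $D \ge 58$ in (iii). Using the lower bounds on $c$, we get
\begin{align*}
\text{(i)} \quad r_V - h &\ge c\,(D/2 - r) - D - 5c \ \ge\ c\,(4D/33 - 5) > 0, \\
\text{(ii)} \quad r_V - h &\ge c\,(D-2) - D - 5c \ \ge\ c\,(D/2 - 7) > 0, \\
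\text{(iii)} \quad r_V - h &\ge c\,(D/2 - r - 2) - (D/2 + r) - 5c \ \ge\ c\,(D/5 - 7) > 0.
\end{align*}
So Lemma \ref{test}(2) applies.

\subsubsection*{Case (iv)}
Suppose $K = \SL(A)$ and $c = 2$. We use Lemma \ref{tensor} for $V = A \ot A' \ot C$. If $z$ is scalar, then $r_V \ge 2nr > D \ge h$. Otherwise $\delta(z) = 1/2$, and
\[
r_V \ge n^2\bigl(\delta(x) + \tfrac12\bigr) = D + n^2/2 > D + 2 \ge h.
\]

Finally, suppose $K = \Sp(A)$ and $c = 1$. A group element $x$ has the same value of $\delta$ on $A'$ as on $A$, so $r_V \ge D > D/2 + r \ge h$. A Lie algebra element $x$ acts on $A \ot A'$ as $x \ot 1$. As $x$ is not scalar, this operator has no eigenvector of full rank $n$, whereas a generic $v$ has full rank.
\end{proof}

\section{Proof of Theorem \ref{B}}

\begin{proof}[Proof of Theorem \ref{B}]
The two conditions are necessary by Proposition \ref{nec}. If they hold, then so does \eqref{standing}, and $G$ acts generically freely by Proposition \ref{large} or Proposition \ref{small}, according as $c_1 \ge 12$ or $c_1 \le 11$.
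\end{proof}

For connected irreducible groups, what remains are the reduced pairs with $\dim V \le 1000$ that are covered by neither Theorem \ref{A} nor Proposition \ref{region}. The simple ones are treated in \cite{GL,GG2,GG3}, and characteristic zero is treated in \cite{El,Po}. It would be interesting to know how the list for non-simple groups changes in small characteristic.

\end{document}
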